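\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\zipped}[2]{\lfloor#1\rfloor_{#2}}

\begin{document}

\title[Negatively curved manifolds that do not virtually fiber]
{Negatively curved manifolds\\ that do not virtually fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C20, 57R70; Secondary 20F65, 57R19, 22E40}

\begin{abstract}
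In dimension $9$ and in every odd dimension at least $13$, we construct a
closed Riemannian manifold of negative sectional curvature no finite cover of
which fibers over the circle. The virtual fibering theorem for $3$-manifolds
therefore does not extend to negatively curved manifolds of odd dimension.

The obstructions, one of which is stated in terms of
the Novikov fundamental group, force every non exact Morse closed
$1$-form, on every finite cover, to have a zero of index $1$ in dimension
$4k+1$, and of index $3$ in dimension $4k+3$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M$ be a closed connected smooth manifold. A fibration of $M$ over the
circle gives a closed $1$-form without zeros, and $M$ is said to
\emph{virtually fiber} if one of its finite covers admits such a fibration.

Every closed hyperbolic $3$-manifold virtually fibers, by Agol's answer
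\cite{Agol} to a question of Thurston. By geometrization, the same is true of
every closed $3$-manifold of negative sectional curvature. In even dimensions
this fails, since closed hyperbolic manifolds have non zero Euler
characteristic.

\smallskip

In odd dimensions $n\geq5$ the Euler characteristic vanishes, and there is
evidence on both sides. Cusped hyperbolic manifolds that fiber were found in
dimension $5$ by Italiano, Martelli and Migliorini \cite{IMM}, and there are
now examples in dimension $7$, see \cite{Guo}. Kielak's theorem \cite{Kielak}
is the first step of a general program toward virtual fibering, described in
\cite{IMN}. On the other hand, Avramidi, Okun and Schreve \cite{AOS} used mod
$p$ homology growth to build closed aspherical $7$-manifolds with word
hyperbolic fundamental group that do not virtually fiber. Their construction
does not provide a Riemannian metric of negative curvature. To our knowledge,
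the following question was open:
\begin{quote}
\emph{Does every closed Riemannian manifold of odd dimension and negative
sectional curvature virtually fiber?}
\end{quote}

The purpose of this paper is to answer it in the negative. A closed $1$-form
is called Morse if its local primitives are Morse functions. In particular, a
closed form without zeros is Morse and non exact.

\begin{theorem}\label{thm:main}
Let $n\geq9$ be odd, $n\neq11$. Put $r=1$ if $n\equiv1\pmod4$ and $r=3$ if
$n\equiv3\pmod4$. There is a closed connected Riemannian $n$-manifold $M$ of
negative sectional curvature such that, for every connected finite cover $M'$
of $M$:
\begin{enumerate}
\item every non exact Morse closed $1$-form on $M'$ has a zero of index $r$
and a zero of index $n-r$; in particular $M'$ does not fiber over the circle;
\item the kernel of an epimorphism $\pi_1(M')\to\Z$ is never finitely
generated if $r=1$, and is never of type $\FP_3(\Q)$ if $r=3$.
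\end{enumerate}
If $r=1$ and $\varepsilon>0$ is given, the curvature of $M$ can be taken in
$[-4-\varepsilon,-1]$.
\end{theorem}

\begin{remark}
Point (2) only involves the fundamental group, so no closed manifold homotopy
equivalent to $M$ virtually fibers. When $r=1$ and $\varepsilon$ is small, the
first $L^2$-Betti number of $M$ vanishes by \cite{DX}. Hence negative
curvature cannot replace the RFRS hypothesis in \cite{Kielak}.
\end{remark}

\begin{remark}
We do not settle the dimensions $5$, $7$ and $11$ (see Section
\ref{sec:left}), and we say nothing about constant curvature.
\end{remark}

The difficulty is to control all the cohomology classes of all the finite
covers at once. We place in $M$ a submanifold $V$ whose fundamental group has
Kazhdan's property (T). Every class $u$ then vanishes on the lifts of $V$, and
it remains to see when the existence of such a submanifold forces zeros.

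In codimension one, the answer is given by the Novikov fundamental group
$\pi_1(\widetilde M,u)$ of Barraud, Gadbled, Golovko and L\^e \cite{BGGL},
taken on the universal cover $\widetilde M$.

\begin{theorem}\label{thm:one}
Let $M$ be a closed connected Riemannian manifold of negative curvature,
$V\subset M$ a closed connected embedded totally geodesic hypersurface, and
$u\in H^1(M;\R)$ a non zero class with $u|_V=0$. Then
$\pi_1(\widetilde M,u)$ surjects onto $\Z$. Every Morse form in the class $u$
has a zero of index $1$, and if $u$ is integral, the kernel of
$u:\pi_1(M)\to\Z$ is not finitely generated.
\end{theorem}

The known negatively curved manifolds with property (T) have dimension
divisible by $4$, so dimension $4k+3$ calls for an obstruction in codimension
$3$. The real Euler class of the normal bundle is then zero, and we use a
secondary obstruction instead.

\begin{theorem}\label{thm:three}
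Let $M$ be a closed connected oriented manifold, and $V\subset M$ a closed
connected oriented submanifold of codimension $3$, with normal bundle $\nu$,
such that $H^*(M;\R)\to H^*(V;\R)$ is onto. Let $u\in H^1(M;\Z)$ be a
primitive class with $u|_V=0$, and $\widehat M$ the associated infinite cyclic
cover.

If $H_3(\widehat M;\R)$ is finite dimensional, then the Pontryagin class
$p_1(\nu)\in H^4(V;\R)$ is the square of a class in $H^2(V;\R)$.
\end{theorem}

The submanifolds are provided by the following statement.

\begin{theorem}\label{thm:realize}
Let $V$ be a closed connected Riemannian manifold of negative curvature. Let
$\nu$ be either a non trivial real line bundle over $V$, or a vector bundle of
rank at least $3$. Then there is a closed connected Riemannian manifold $M$ of
negative curvature that contains a rescaled copy of $V$ as a totally geodesic
submanifold with normal bundle $\nu$. Moreover:
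\begin{enumerate}
\item if $\nu$ has rank at least $3$, then $\pi_1(V)$ is a retract of
$\pi_1(M)$;
\item if $\nu$ has rank $1$, the curvature of $V$ lies in $[-4,-1]$, and
$\varepsilon>0$, then the curvature of $M$ can be taken in
$[-4-\varepsilon,-1]$.
\end{enumerate}
\end{theorem}

\bigskip

As in \cite{BGGL}, one can regard the quotients of a cover by
its sublevels as a projective system of \emph{spaces}, and not only of chain
complexes. A submanifold on which $u$ vanishes maps this whole system to a
Thom space. Theorem \ref{thm:one} is the effect of this map on fundamental
groups. Theorem \ref{thm:three} comes from cup products between two primitives of
a Thom form.

The last assertion of Theorem \ref{thm:one} is a geometric form of a familiar
fact about characters that vanish on the edge group of a splitting, see Brown
\cite{Brown}. The fiber integral used for Theorem \ref{thm:three} is the one
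that appears in the work of Bott and Cattaneo \cite{BC}.

Theorem \ref{thm:realize} rests on Ontaneda's Riemannian hyperbolization
\cite{Ontaneda}, which smooths the strict hyperbolization of Charney and Davis
\cite{CD}. We combine it with a variant of Anderson's metrics on vector
bundles \cite{Anderson}. Relative hyperbolization has been used before to put
prescribed subgroups, Kazhdan groups among them, inside aspherical manifolds,
see Belegradek \cite{Bel07} and Lafont and Ruffoni \cite{LR}. We claim no
novelty for that device.

\bigskip

Section 2 recalls the Novikov fundamental group and defines the Thom maps.
Section 3 proves Theorem \ref{thm:one}, and Section 4 proves Theorem
\ref{thm:three}. Section 5 constructs the examples and proves Theorems
\ref{thm:realize} and \ref{thm:main}.

\section{Collapsed sublevels and Thom maps}

\subsection{The projective system}

Let $M$ be a closed connected manifold and $\alpha$ a closed $1$-form in a non
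zero class $u$. We also view $u$ as a homomorphism $\pi_1(M)\to\R$. Let
$\overline M\to M$ be a connected regular cover on which $\alpha$ has a
primitive $f$. For a deck transformation $g$ we have
$$
f(gx)=f(x)+u(g).
$$
The function $f$ is Lipschitz for any metric lifted from $M$. For $h\in\R$ let
$$
\zipped{\overline M}{h}=\overline M/\{f\leq h\},
$$
pointed at the collapsed sublevel. For $h<h'$ there is a projection
$\zipped{\overline M}{h}\to\zipped{\overline M}{h'}$.

\begin{definition}[\cite{BGGL}]
The Novikov fundamental group is
$$
\pi_1(\overline M,u)=\varprojlim_{h\to-\infty}\pi_1(\zipped{\overline M}{h}).
$$
\end{definition}

A path $\gamma:\R\to\overline M$ with $f(\gamma(s))\to-\infty$ as
$s\to\pm\infty$ projects to a loop in each $\zipped{\overline M}{h}$, and so
defines an element $[\gamma]$ of this group.

\begin{theorem}[{\cite[Theorem 1.1]{BGGL}}]\label{thm:BGGL}
Up to isomorphism, $\pi_1(\overline M,u)$ does not depend on the choice of
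$\alpha$ in $u$ or of $f$. If $\alpha$ is Morse with $m$ zeros of index $1$,
this group is generated, up to deck transformations and completion, by at most
$m$ elements. In particular it is trivial if $m=0$.
\end{theorem}

\subsection{Submanifolds of bounded height}

Let $V\subset M$ be a closed connected submanifold with $u|_V=0$, and $D$ a
closed tubular neighborhood of $V$. Let $\overline D$ be a component of the
preimage of $D$ in $\overline M$. Its stabilizer acts cocompactly on it and
preserves $f$. Hence $f$ is bounded on $\overline D$.

For $h<\inf_{\overline D}f$, the map that collapses the complement of the
interior of $\overline D$ is constant on $\{f\leq h\}$. It therefore induces
pointed maps
\begin{equation}\label{eq:thom}
\theta_h:\zipped{\overline M}{h}\longrightarrow
\overline D/\partial\overline D ,
\end{equation}
which commute with the projections. We call them the \emph{Thom maps} of $V$.

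\section{Hypersurfaces and the Novikov fundamental group}

In this section $M$, $V$ and $u$ are as in Theorem \ref{thm:one}, and we work
on the universal cover $\widetilde M$. A component $\widetilde V$ of the
preimage of $V$ is a complete totally geodesic hypersurface of a Hadamard
manifold. For $x\in\widetilde V$ we thus have
$\widetilde V=\exp_x(T_x\widetilde V)$. Its complement has two components,
which we call the sides of $\widetilde V$. They are the images under $\exp_x$
of two open half-spaces.

\subsection{A path crossing the hypersurface}

\begin{lemma}\label{lem:path}
There is a path $\gamma:\R\to\widetilde M$ such that $f(\gamma(s))\to-\infty$
as $s\to\pm\infty$, and whose two ends lie on opposite sides of
$\widetilde V$.
\end{lemma}

\begin{proof}
Choose $g\in\pi_1(M)$ with $u(g)<0$. It acts on $\widetilde M$ as a hyperbolic
isometry. The attracting fixed points of its conjugates form an orbit of
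$\pi_1(M)$ in the sphere at infinity. This orbit is dense, because $M$ is
closed and negatively curved.

Fix a side of $\widetilde V$. The rays from $x$ that enter this side determine
a non empty open subset of the sphere at infinity. Let $g'$ be a conjugate of
$g$ whose attracting point is in this subset. Join $x$ to $g'x$ by an arc, and
concatenate the images of this arc under $g'^j$, $j\geq0$. The resulting
half-infinite path converges to the attracting point of $g'$ in the cone
topology, so it eventually stays in the chosen side. Along it $f$ tends to
$-\infty$, since $f\circ g'^j=f+ju(g)$.

Doing this for both sides gives the two halves of $\gamma$.
\end{proof}

\subsection{Morse theoretic consequences}

\begin{proof}[Proof of Theorem \ref{thm:one}]
The lifted tubular neighborhood of $\widetilde V$ is a product
$\widetilde V\times[-1,1]$, even if $V$ is one-sided in $M$. Composing the
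Thom maps \eqref{eq:thom} with the projection to $[-1,1]/\{\pm1\}=S^1$, and
passing to the limit, we get a homomorphism
$$
\pi_1(\widetilde M,u)\longrightarrow\pi_1(S^1)=\Z .
$$
It sends the class of the path $\gamma$ of Lemma \ref{lem:path} to the
intersection number of $\gamma$ with $\widetilde V$, which is $\pm1$. So it is
onto. By Theorem \ref{thm:BGGL}, a Morse form in the class $u$ has a zero of
index $1$.

Now let $u$ be integral, and suppose that its kernel is finitely generated.
Let $\widehat M=\widetilde M/\ker u$, and let $t$ be the generator of its deck
group that lowers $f$. There is a compact path connected set
$C_0\subset\widehat M$ that meets $tC_0$ and such that
$\pi_1(C_0)\to\pi_1(\widehat M)$ is onto. After translating $C_0$, we may
assume that $f<\inf_{\widetilde V}f$ on $C_0$. The preimage $C$ in
$\widetilde M$ of $\bigcup_{j\geq0}t^jC_0$ is then connected and disjoint from
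$\widetilde V$.

Every point of $\widetilde M$ of low enough height is within a uniformly
bounded distance of $C$. As $f$ is Lipschitz, $\gamma(s)$ can be joined to $C$
by a path missing $\widetilde V$ when $|s|$ is large. The two ends of $\gamma$
are then on the same side of $\widetilde V$, a contradiction.
\end{proof}

\section{Submanifolds of codimension three}

In this section $M$, $V$, $u$ and $\widehat M$ are as in Theorem
\ref{thm:three}, and $H_3(\widehat M;\R)$ is finite dimensional. Cohomology is
de Rham cohomology. The primitive $f:\widehat M\to\R$ is proper.

Since $u|_V=0$, a tubular neighborhood $D$ of $V$ lifts diffeomorphically to
$\widehat M$. We fix a lift and still write $V\subset D\subset\widehat M$. The
restriction $H^*(\widehat M)\to H^*(V)$ is onto, because this already holds
for the classes pulled back from $M$. Let $\tau$ be a Thom form of $V$: a
closed $3$-form supported in the interior of $D$, with integral $1$ on each
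fiber of $D\to V$.

\subsection{Two primitives of the Thom form}

The following lemma says that the Thom maps of $u$ and of $-u$ both kill the
Thom class when the level is low enough.

\begin{lemma}\label{lem:primitives}
There are $2$-forms $\beta_+$, $\beta_-$ on $\widehat M$ and a number $h$ such
that
$$
d\beta_+=d\beta_-=\tau,\qquad
\beta_+=0\text{ on }\{f\leq-h\},\qquad
\beta_-=0\text{ on }\{f\geq h\}.
$$
\end{lemma}

\begin{proof}
Let $\Lambda=\R[t,t^{-1}]$ act on forms through the deck group, with $t$
moving supports upward. A triangulation of $M$ makes $C_*(\widehat M;\R)$ a
finite complex of finitely generated free $\Lambda$-modules. Up to the
involution $t\mapsto t^{-1}$, its $\Lambda$-dual is the complex of compactly
supported cochains. Hence $H^3_c(\widehat M)$ and $H_3(\widehat M;\R)$ have
the same rank over $\Lambda$. This rank is $0$ by assumption.

So there are a non zero $P\in\Lambda$ and a compactly supported $2$-form
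$\beta$ with $P\cdot\tau=d\beta$. Let $P_+^{-1}\in\R((t))$ and
$P_-^{-1}\in\R((t^{-1}))$ be the inverses of $P$ in the two fields of Laurent
series, and put
$$
\beta_\pm=P_\pm^{-1}\cdot\beta .
$$
These are locally finite sums of translates of $\beta$. The function $f$ is
bounded below on the support of $\beta_+$ and above on the support of
$\beta_-$. Finally $d\beta_\pm=P_\pm^{-1}P\cdot\tau=\tau$.
\end{proof}

\subsection{Products on the normal sphere bundle}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $\pi:B=\partial D\to V$ be the normal sphere bundle, and let $W$ be the
complement in $\widehat M$ of the interior of $D$. On $W$ the forms
$\beta_\pm$ are closed. The product $\beta_+\wedge\beta_-$ has compact
support, because $f$ is proper. So, for every closed form $z$ on $\widehat M$
of the appropriate degree, Stokes' formula on $W$ gives
\begin{equation}\label{eq:stokes}
\int_B z\wedge\beta_+^{\,j}\wedge\beta_-=0,\qquad j=1,2 .
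\end{equation}
The class of $z|_B$ is $\pi^*[z|_V]$, and $[z|_V]$ is an arbitrary class on
$V$. By Poincar\'e duality on $V$, \eqref{eq:stokes} means that
\begin{equation}\label{eq:push}
\pi_*[\beta_+\wedge\beta_-]=0\in H^2(V),\qquad
\pi_*[\beta_+^2\wedge\beta_-]=0\in H^4(V),
\end{equation}
where the forms are restricted to $B$ and $\pi_*$ is integration along the
fibers.

Let $e\in H^2(B)$ be the Euler class of the vertical tangent bundle $T^v$. We
have $\pi^*\nu=T^v\oplus\R$, hence
$$
e^2=\pi^*p_1(\nu),\qquad \pi_*e=2,\qquad \pi_*\circ\pi^*=0 .
$$
By Stokes' formula on the fibers of $D$, each $\beta_\pm$ has integral $1$ on
the fibers of $B$. By the Leray--Hirsch theorem there are classes
$a_\pm\in H^2(V)$ with
$$
2[\beta_\pm|_B]=e+\pi^*a_\pm .
$$
The first equation of \eqref{eq:push} now reads
$$
0=\pi_*\big((e+\pi^*a_+)(e+\pi^*a_-)\big)=2(a_++a_-).
$$
Put $a=a_+=-a_-$. The second equation reads
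$$
0=\pi_*\big((e+\pi^*a)^2(e-\pi^*a)\big)
=\pi_*\big((e+\pi^*a)\,\pi^*(p_1(\nu)-a^2)\big)=2\big(p_1(\nu)-a^2\big).
$$
Thus $p_1(\nu)=a^2$.
\end{proof}

\begin{remark}
If $V$ is contained in a fiber of a fibration $M\to S^1$, then $\nu$ splits
off a trivial line, and $p_1(\nu)$ is the square of the Euler class of the
complementary plane bundle. Theorem \ref{thm:three} reaches the same
conclusion without moving $V$ into a fiber.
\end{remark}

\section{Examples}

\subsection{Negatively curved vector bundles}

Anderson \cite{Anderson} showed that a vector bundle over a closed negatively
curved manifold has a complete metric of negative curvature. We need such a
metric with a prescribed shape at infinity, so we give a proof.

\begin{proposition}\label{prop:bundle}
Let $V$ be a closed Riemannian manifold of negative curvature, $E$ the total
space of a vector bundle $\nu$ over $V$, and $B$ its sphere bundle. Then $E$
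has a metric of negative curvature for which the zero section is a totally
geodesic rescaled copy of $V$, and which outside a disc bundle is isometric to
$$
\big([T_0,\infty)\times B,\ ds^2+e^{2s}g_B\big)
$$
for some $T_0$ and some metric $g_B$ on $B$.

If $\nu$ has rank $1$, the curvature of $V$ lies in $[-4,-1]$, and $\delta>0$,
then the curvature of $E$ can be taken in $[-4-\delta,-1+\delta]$.
\end{proposition}

\begin{proof}
\emph{Rank one.} Let $t$ be the norm on the fibers, and consider the metric
$dt^2+\varphi(t)^2g_V$. At each point its sectional curvatures are convex
combinations of $-\varphi''/\varphi$ and $(K_V-\varphi'^2)/\varphi^2$, where
$K_V$ is a sectional curvature of $V$. For $\varphi=\cosh$ they are negative,
and they lie in $[-4,-1]$ if $K_V$ does. Take
$$
\varphi(t)=\tfrac12\big(e^t+\chi(t-T_1)e^{-t}\big),
$$
where $\chi$ is a fixed smooth function equal to $1$ on $(-\infty,0]$ and to
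$0$ on $[1,\infty)$. For $t\geq T_1$ the curvatures are $-1+O(e^{-2T_1})$. A
large $T_1$ gives the result.

\smallskip

\emph{Higher rank, near the zero section.} Choose a Euclidean structure and a
metric connection on $\nu$, and let $t=|v|$ be the norm of a vector $v$. For
$\lambda>0$, declare horizontal and vertical vectors orthogonal and put
$$
g^\lambda=\cosh^2(\lambda t)\,g_V\ \oplus\
\big(dt^2+\lambda^{-2}\sinh^2(\lambda t)\,g_{\mathrm{round}}\big).
$$
Let $g^0$ be the limit as $\lambda\to0$, for which the fibers are Euclidean.
These are smooth metrics on $E$. The zero section is totally geodesic for all
of them, as the fixed set of the isometry $v\mapsto-v$. In a local orthonormal
trivialization,
$$
g^\lambda-g^0=\lambda^2\Big(|v|^2g_V+\tfrac13\big(|v|^2|dv|^2-\langle
v,dv\rangle^2\big)\Big)+O(|v|^3).
$$
So the two metrics have the same $1$-jet along $V$, and the difference of
their curvature tensors at a point of $V$ depends only on the displayed
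quadratic term. It can therefore be computed with $V$ flat and the connection
trivial. In that case $g^0$ is flat and $g^\lambda$ is a warped product over a
hyperbolic space.

Let $\omega$ be a unit decomposable bivector at a point of $V$. Write
$\omega=\omega_H+\omega'$, with $\omega_H\in\Lambda^2TV$ and $\omega'$
orthogonal to $\Lambda^2TV$. The warped product formulas give, for the
sectional curvatures,
$$
K^\lambda(\omega)=K^0(\omega)-\lambda^2|\omega'|^2 .
$$
The bivector $\omega_H$ is decomposable, and $V$ is totally geodesic and
negatively curved. So there are constants $c_1,c_2>0$, independent of
$\lambda$, with
$$
K^\lambda(\omega)\leq-c_1|\omega_H|^2+2c_2|\omega_H||\omega'|
+(c_2-\lambda^2)|\omega'|^2 .
$$
Fix $\lambda$ so large that the right hand side is negative. Then $g^\lambda$
has negative curvature on $\{t\leq2\eta\}$ for some $\eta>0$.

\smallskip

\emph{Higher rank, away from the zero section.} On $(0,\infty)\times B$ we
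have $g^\lambda=dt^2+g_t$, and the shape operator
$S=\frac12g_t^{-1}\partial_tg_t$ is positive definite. Modify the family $g_t$
for $t\geq2\eta$ so that it is constant for $t\geq3\eta$. We look for a metric
of the form $dt^2+\varphi(t)^2g_t$.

Every tangent plane has a basis $Y/\varphi$, $a\partial_t+bX/\varphi$, where
$X,Y$ are tangent to $B$ and $g_t$-orthonormal, and $a^2+b^2=1$. For
$\varphi=1$, the Riccati, Codazzi and Gauss equations give its curvature as
the value at $(a,b)$ of the quadratic form
$$
q(a,b)=-a^2\langle(S'+S^2)Y,Y\rangle+2ab\,C+b^2(k-\Delta).
$$
Here $C$ is the Codazzi term, which is linear in the covariant derivative of
$S$ along $B$, the number $k$ is the curvature of $g_t$ on the plane $(X,Y)$,
and
$$
\Delta=\langle SX,X\rangle\langle SY,Y\rangle-\langle SX,Y\rangle^2 .
$$
Put $\mu=\varphi'/\varphi$. Multiplying $g_t$ by $\varphi^2$ replaces $S$ by
$S+\mu$, $C$ by $C/\varphi$ and $k$ by $k/\varphi^2$. So the curvature of the
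plane for the new metric is
\begin{equation}\label{eq:curv}
\begin{split}
q(a,b/\varphi)&-a^2\big(\varphi''/\varphi+2\mu\langle SY,Y\rangle\big)\\
&-b^2\big(\mu^2+\mu\langle SX,X\rangle+\mu\langle SY,Y\rangle
+(1-\varphi^{-2})\Delta\big).
\end{split}
\end{equation}

For $\kappa$ large, choose a smooth convex function $\varphi$ equal to $1$ on
$[0,\eta]$ and to $2e^{\kappa(t-2\eta)}$ on $[2\eta,\infty)$. For
$t\leq2\eta$, the form $q$ is negative definite, $S$ is positive,
$\varphi\geq1$ and $\varphi',\varphi''\geq0$. Hence \eqref{eq:curv} is
negative there. For $t\geq2\eta$, we have $\mu=\kappa$ and
$\varphi''/\varphi=\kappa^2$, while $S$ and the coefficients of $q$ are
bounded independently of $\kappa$. There \eqref{eq:curv} equals
$-\kappa^2+O(\kappa)$, which is negative for $\kappa$ large.

Finally, multiply the metric by $\kappa^2$ and put $s=\kappa t$. For
$s\geq3\kappa\eta$ it has the required form.
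\end{proof}

\subsection{Closing up}

We use Riemannian hyperbolization in its relative form.

\begin{theorem}[Ontaneda \cite{Ontaneda}]\label{thm:ontaneda}
Let $W$ be a compact connected smooth $n$-manifold whose boundary $B$ is non
empty and connected, with $\mathrm{Wh}(\pi_1(B))=0$. Let $g_B$ be a Riemannian
metric on $B$, and let $\delta>0$ and $T_0\in\R$. Then there are $T\geq T_0$,
a compact connected Riemannian $n$-manifold $W'$ with non empty boundary, and
a continuous map $\rho:(W',\partial W')\to(W,B)$, such that:
\begin{enumerate}
\item the sectional curvatures of $W'$ lie in $[-1-\delta,-1+\delta]$;
\item each component of $\partial W'$ has a collar isometric to
$\big([T,T+1]\times B,\ ds^2+e^{2s}g_B\big)$, with the boundary at $s=T$;
\item $\rho$ maps each component of $\partial W'$ to $B$ by a homotopy
equivalence.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{Ontaneda} this is not isolated as a numbered theorem. It is what the
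proof of Theorem~A there establishes, from the smoothing of cones over
manifolds in \S8.5, before the end is specialized to an almost flat cusp. See
also \cite{Bel13}, where it is applied to other boundaries.

The manifold $W'$ is the strict hyperbolization of $W\cup\mathrm{Cone}(B)$,
with a conical neighborhood of the singular point removed. Points (1) and (2)
describe Ontaneda's metric. Point (3) holds because the hyperbolization map of
\cite{CD} preserves links.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Let $W$ be the disc bundle of $\nu$. Its boundary $B$ is connected, and
$\pi_1(B)$ is $\pi_1(V)$ or a subgroup of index $2$ in it. This is a
torsion-free word hyperbolic group, so its Whitehead group vanishes
\cite{BLR}.

Take the metric on $E$, the metric $g_B$ and the number $T_0$ given by
Proposition \ref{prop:bundle}. Apply Theorem \ref{thm:ontaneda} with a small
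$\delta$. To each boundary component of $W'$, glue a copy of the disc bundle
$N\subset E$ bounded by $\{s=T\}$. The two metrics are $ds^2+e^{2s}g_B$ on
both sides of $s=T$. We obtain a closed connected Riemannian manifold $M$ of
negative curvature, and we let $V\subset M$ be the zero section of one copy of
$N$.

If $\nu$ has rank at least $3$, then $\pi_1(B)\to\pi_1(N)$ is an isomorphism,
so $\pi_1(M)=\pi_1(W')$ by van Kampen's theorem. By Theorem
\ref{thm:ontaneda}(3), the composition
$$
\pi_1(V)\longrightarrow\pi_1(M)=\pi_1(W')\xrightarrow{\ \rho_*\ }\pi_1(W)
$$
is an isomorphism. This proves (1). In case (2) the curvature of $M$ lies in
$[-4-\delta,-1+\delta]$, and a rescaling concludes.
\end{proof}

\subsection{Quaternionic hyperbolic manifolds}

Let $k\geq2$, $G=\Sp(k,1)$ and $K=\Sp(k)\times\Sp(1)$. The group $G$ has
torsion-free cocompact lattices $\Gamma$ \cite{Borel}. The manifold
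$V=\Gamma\backslash G/K$ is closed and orientable, of dimension $4k$, with
curvature in $[-4,-1]$. We call it a quaternionic hyperbolic manifold. Its
finite covers are of the same kind. Since $G$ has property (T) \cite{Kostant},
\begin{equation}\label{eq:T}
H^1(V;\R)=0 .
\end{equation}

The adjoint representation of $\Sp(1)$ defines an oriented bundle
$\cQ\subset\mathrm{End}(TV)$ of rank $3$. It is locally spanned by orthogonal
almost complex structures $J_1,J_2,J_3$ that satisfy the quaternion relations.
Let $\omega_1,\omega_2,\omega_3$ be the associated $2$-forms, and let
$$
\Omega=\omega_1^2+\omega_2^2+\omega_3^2 .
$$
This is a globally defined parallel $4$-form. In the frame $(J_i)$, the
curvature forms $F_{23},F_{31},F_{12}$ of $\cQ$ are
$\omega_1,\omega_2,\omega_3$ multiplied by the same non zero real constant
\cite[Chapter 14]{Besse}. The Chern--Weil form of $p_1$ is
$(F_{23}^2+F_{31}^2+F_{12}^2)/4\pi^2$. Hence
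\begin{equation}\label{eq:p1}
p_1(\cQ)=c\,[\Omega]\qquad\text{with }c>0 .
\end{equation}

\begin{proposition}\label{prop:square}
If $k\geq3$, then $p_1(\cQ)$ is not the square of a class in $H^2(V;\R)$.
\end{proposition}

The proof uses the following known description of harmonic $2$-forms (compare
\cite{SW}).

\begin{lemma}\label{lem:harmonic}
If $k\geq3$, every harmonic $2$-form on $V$ is invariant, at each point, under
the action of $\Sp(1)$ on the tangent space.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be the isotropy representation of $K$, and $\mathfrak t$ the
Lie algebra of a maximal torus of $K$. For $\xi\in i\mathfrak t$, let
$\Phi(\xi)$ be the set of weights of $\mathfrak p_\C$ that are positive on
$\xi$. We use Matsushima's formula \cite[Chapter VII]{BW} and the
classification of Vogan and Zuckerman \cite{VZ} in the following form. Every
complex harmonic $j$-form on $V$ is a sum of forms, each of which takes its
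values in the $K$-isotypic subbundle of highest weight
$\sum_{\beta\in\Phi(\xi)}\beta$, for some dominant $\xi$ with
$|\Phi(\xi)|\leq j$.

The weights of $\mathfrak p_\C$ are $\pm\epsilon_0\pm\epsilon_i$,
$1\leq i\leq k$, where $\epsilon_0$ belongs to $\Sp(1)$ and the $\epsilon_i$
to $\Sp(k)$. If $\epsilon_0(\xi)\neq0$, then for each $i$ at least one of the
four weights $\pm\epsilon_0\pm\epsilon_i$ is positive on $\xi$, so
$|\Phi(\xi)|\geq k\geq3$. For $j=2$ we therefore have $\epsilon_0(\xi)=0$. The
set $\Phi(\xi)$ is then invariant under $\epsilon_0\mapsto-\epsilon_0$, and
the highest weight does not involve $\epsilon_0$. So $\Sp(1)$ acts trivially
on the corresponding representation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:square}]
Let $a$ be a real harmonic $2$-form, and fix a point of $V$. For a unit vector
$x\in\R^3$, the endomorphism $J_x=\sum x_iJ_i$ is a complex structure with
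K\"ahler form $\omega_x=\sum x_i\omega_i$. All the $J_x$ define the same
orientation, which we take as that of $V$. Since $2$-forms commute, the mean
of $\omega_x^{2j}$ over $x\in S^2$ is $\Omega^j/(2j+1)$. In particular
$\Omega^k>0$.

By Lemma \ref{lem:harmonic}, $a$ is invariant under $J_x$, so it has type
$(1,1)$ for $J_x$. It is also orthogonal to $\omega_x$, because the $\omega_i$
span a non trivial irreducible representation of $\Sp(1)$. So $a$ is
primitive, and the pointwise Hodge--Riemann relation gives
$$
a^2\wedge\omega_x^{2k-2}=-(2k-2)!\,|a|^2\,\mathrm{vol}.
$$
Taking the mean over $x$, we get $a^2\wedge\Omega^{k-1}\leq0$.

If $[a]^2=p_1(\cQ)$, then \eqref{eq:p1} gives
$$
0<c\int_V\Omega^k=\int_Va^2\wedge\Omega^{k-1}\leq0,
$$
a contradiction.
\end{proof}

\subsection{Manifolds that do not virtually fiber}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A zero of index $r$ of $-\alpha$ is a zero of index $n-r$ of $\alpha$. In (1)
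it is therefore enough to find a zero of index $r$.

\smallskip

\emph{The case $n=4k+1$, $k\geq2$.} Let $\Gamma_0$ be a torsion-free cocompact
lattice in $\Sp(k,1)$. It is a finitely generated linear group in
characteristic zero and is not virtually solvable, so it has a finite quotient
of even order \cite{Lubotzky}. Let $\Gamma\leq\Gamma_0$ be the preimage of a
subgroup of order $2$. The manifold $V=\Gamma\backslash G/K$ then carries a
non trivial real line bundle. Let $M\supset V$ be given by Theorem
\ref{thm:realize}(2).

Let $M'$ be a connected finite cover of $M$, and $V'\subset M'$ a component of
the preimage of $V$. It is a closed embedded totally geodesic hypersurface. By
\eqref{eq:T}, every class $u\in H^1(M';\R)$ vanishes on $V'$. Theorem
\ref{thm:one} gives (1) and (2).

\smallskip

\emph{The case $n=4k+3$, $k\geq3$.} Let $V$ be a quaternionic hyperbolic
manifold of dimension $4k$, with fundamental group $\Gamma$. Apply Theorem
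\ref{thm:realize} to $\nu=\cQ$. We get a manifold $M\supset V$ and a
retraction $R:\pi_1(M)\to\Gamma$.

Let $M'$ be a connected finite cover of $M$. Let $\Pi'\leq\pi_1(M)$ be the
fundamental group of a connected orientable finite cover of $M'$, and put
$$
\Gamma''=\Pi'\cap\Gamma,\qquad \Pi''=\Pi'\cap R^{-1}(\Gamma'').
$$
The subgroup $\Pi''$ has finite index, $\Pi''\cap\Gamma=\Gamma''$, and $R$
retracts $\Pi''$ onto $\Gamma''$. Let $M''\to M'$ be the corresponding cover.
It contains $V''=\Gamma''\backslash G/K$ as a component of the preimage of
$V$, and the normal bundle of $V''$ is its bundle $\cQ$. Both manifolds are
aspherical, so $R$ shows that $H^*(M'';\R)\to H^*(V'';\R)$ is onto. By
\eqref{eq:T}, every class of degree $1$ vanishes on $V''$. Theorem
\ref{thm:three} and Proposition \ref{prop:square} now imply:
\begin{equation}\label{eq:infinite}
\dim H_3(\widehat{M''};\R)=\infty\quad
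\text{for every connected infinite cyclic cover }\widehat{M''}\to M''.
\end{equation}

Suppose that an epimorphism $\pi_1(M')\to\Z$ has a kernel of type $\FP_3(\Q)$.
The intersection of this kernel with $\Pi''$ has finite index in it, so it is
also of type $\FP_3(\Q)$, and its third real homology is finite dimensional.
It is the fundamental group of an infinite cyclic cover of the aspherical
manifold $M''$. This contradicts \eqref{eq:infinite} and proves (2).

Suppose that a non exact Morse closed $1$-form on $M'$ has no zero of index
$3$. Its pullback $\alpha$ to $M''$ has the same properties. Represent a basis
of $H^1(M'';\R)$ by closed forms that vanish near the zeros of $\alpha$.
Adding a small combination of these forms and multiplying by a positive
constant, we make the class of $\alpha$ integral and primitive, without
changing the zeros or their indices. By the Novikov inequalities
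\cite{Novikov,Farber}, the rank of $H_3(\widehat{M''};\R)$ over
$\R[t,t^{-1}]$ is at most the number of zeros of index $3$, which is $0$. A
finitely generated $\R[t,t^{-1}]$-module of rank $0$ is finite dimensional.
This contradicts \eqref{eq:infinite} and proves (1).
\end{proof}

\subsection{The remaining dimensions}\label{sec:left}

Dimension $11$ corresponds to $k=2$. The proof of Lemma \ref{lem:harmonic}
then allows a second type of harmonic $2$-forms, and Proposition
\ref{prop:square} is no longer available. The rest of the argument is
unchanged. An $11$-dimensional example would follow from a quaternionic
hyperbolic $8$-manifold such that $p_1(\cQ)$ is not a square in any finite
cover.

In dimensions $5$ and $7$ the submanifold itself is missing. We know of no
closed negatively curved manifold of dimension less than $8$ all of whose
finite covers have first Betti number $0$. By Theorems \ref{thm:one} and
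\ref{thm:realize}, such a manifold of dimension $4$ or $6$ with a non trivial
double cover would give an example in dimension $5$ or $7$.

\end{document}
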